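\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\Str}{\mathrm{Str}\,}
\newcommand{\inc}{\mathrm{inc}\,}
\newcommand{\E}{\mathbf{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\pf}[1]{\noindent{\it Proof#1.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{Universality of characteristic polynomials and eigenvalue statistics for random band matrices at the threshold}
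\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $n\times n$ one-dimensional Hermitian random band matrices with bandwidth $W\sim\sqrt n$, a general variance profile, a general distribution of the entries, and periodic or Neumann boundary conditions. We prove that the normalized characteristic polynomial and the local eigenvalue process converge in law at every bulk energy. The limit depends only on the boundary condition and on one number, the ratio of the size of the system to the localization length. The proof uses Schwinger--Dyson equations and needs neither unitary invariance nor a transfer operator.
\end{abstract}

\section{Introduction}
Let $H$ be an $n\times n$ Hermitian matrix with entries $H_{ab}=\sqrt{J_{ab}}\,\chi_{ab}$, where the $\chi_{ab}$, $a\le b$, are independent and
\begin{equation}\label{ent}
\E\chi_{ab}=0,\quad \E|\chi_{ab}|^2=1,\quad \E\chi_{ab}^2=0\ \ (a\ne b),\quad \E|\chi_{ab}|^p\le C_p\ \ \text{for all }p.
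\end{equation}
The variances come from an even probability distribution $f$ on $\mathbb Z$,
\begin{equation}\label{f}
c\,1_{|a|\le cW}\le Wf(a)\le Ce^{-c|a|/W},\qquad D:=\frac12\sum_a a^2f(a)\asymp W^2,
\end{equation}
with periodic or Neumann boundary conditions:
\begin{equation}\label{bc}
J_{ab}=\sum_{j\in\mathbb Z}f(a-b+jn)\quad\text{or}\quad J_{ab}=\sum_{j\in\mathbb Z}\big(f(a-b+2jn)+f(a+b-1+2jn)\big).
\end{equation}
Examples are the flat band and $J_D=(-D\Delta+1)^{-1}$. The limiting density of states is $\rho(E)=(2\pi)^{-1}\sqrt{4-E^2}$. If $\lambda_j$ are the eigenvalues of $H$ and $\rho=\rho(E)$, put
\begin{gather*}
x_j=n\rho\,(\lambda_j-E),\qquad \cX_n=\sum_j\delta_{x_j},\qquad \tau_n=\frac{n}{D(2\pi\rho)^2},\\
\zeta_n(\xi)=e^{-\xi E/2\rho}\,\frac{\det(E+\xi/n\rho-H)}{\det(E-H)},\qquad
s_n(\xi)=\frac E{2\rho}+\sum_j\frac1{x_j-\xi}.
\end{gather*}
Thus $s_n=-\zeta_n'/\zeta_n$. On the event $\det(E-H)=0$ we set $\zeta_n=1$.

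According to the physical predictions \cite{CMI,FM}, the local statistics are those of the GUE for $W\gg\sqrt n$, are Poisson for $W\ll\sqrt n$, and are governed in between by the single parameter $\tau_n$. For $W\ge n^{1/2+\epsilon}$ the prediction was proved by Yau and Yin \cite{YY} for a Gaussian block model, and by Erd\H os and Riabov \cite{ER} for general profiles and entries. On the other side, Drogin \cite{Dr} proved localization, and Fan and Zou \cite{FZ} proved Poisson statistics for a real Gaussian block model with $W^2\log n\ll n$.

Two results are known at the threshold itself. Continuing \cite{S14,SS}, T.~Shcherbina \cite{S19} found the limit of the normalized average $\E\{\det(x_1-H)\det(x_2-H)\}$ for the Gaussian Neumann ensemble with $J=J_{W^2}$ and $n=C_*W^2$. It is a function of the constant $C^*=\tau_n$. This one average does not determine the law of the characteristic polynomial or of its zeros, and \cite{S19} points to the eigenvalue correlations as the next problem. Ghosal and Remy \cite{GR} solved that problem for one model, using its exact unitary invariance. Split the circle into blocks of $W$ sites, and let $B_{\mathsf b}$ have entries $(1-2\mathsf b)/W$ inside a block, $\mathsf b/W$ between adjacent blocks, and $0$ otherwise. We need the following case of their results.

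\begin{theorem}[\textbf{\cite{GR}}]\label{thm:GR}
For the Gaussian ensemble with $J=B_{1/3}$, $E=0$ and $n/W^2\to\tau\in(0,\infty)$, the process $\cX_n$ converges in law to a process $\cX^{\rm bl}_\tau$. This process tends to the sine process as $\tau\to0$, and to the Poisson process of intensity one as $\tau\to\infty$.
\end{theorem}

We prove that a critical limit exists for the whole class (\ref{ent}) -- (\ref{bc}), which contains the ensemble of \cite{S19}, and that it is universal.

\begin{theorem}\label{thm:main}
Fix the boundary condition. There are functions $\Phi_k(\tau;\xi_1,\dots,\xi_k)$ and random entire functions $\zeta_\tau$ with zero processes $\cX_\tau$, $\tau>0$, with the following properties. Take any ensembles (\ref{ent}) -- (\ref{bc}) with $\log n/\log W\to2$, and energies $E$ in a compact subset of $(-2,2)$.
\begin{enumerate}
\item[(i)] For fixed $\xi_1,\dots,\xi_k\in\mathbb C\setminus\mathbb R$ and every $\epsilon>0$,
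\[
\E\{s_n(\xi_1)\cdots s_n(\xi_k)\}=\Phi_k(\tau_n;\xi_1,\dots,\xi_k)+O(n^{-1/4+\epsilon}).
\]
\item[(ii)] If $\tau_n\to\tau\in(0,\infty)$, then $\zeta_n\to\zeta_\tau$ in law for locally uniform convergence. Moreover $\cX_n\to\cX_\tau$ in law, and all correlation functions converge vaguely. The process $\cX_\tau$ is stationary with intensity one.
\item[(iii)] In the periodic case $\cX_\tau=\cX^{\rm bl}_{4\tau/3}$ in law. In this case $\cX_n$ converges to the sine process if $\tau_n\to0$, and to the Poisson process if $\tau_n\to\infty$, however slowly.
\end{enumerate}
\end{theorem}

\begin{remark}
The entries may be discrete, and there is no averaging in $E$. The profile and the energy enter only through $\tau_n$, which is the constant $C^*$ of \cite{S19}. Theorem \ref{thm:GR} is used only for (iii).
\end{remark}
\begin{remark}
The theorem concerns the law of $\zeta_n$ and gives no new asymptotics for averages of unnormalized determinants. We do not give a closed formula for $\Phi_k$, do not take the limits $\tau\to0,\infty$ in the Neumann case, and do not treat real symmetric matrices.
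\end{remark}

The proof works with the fields of the supersymmetric method \cite{Ef,FM}, but only through Wick's rule and the cumulant expansion \cite{KKP}. Ward identities were used to control a supersymmetric model in \cite{DSZ}, and underlie the sum zero property of \cite{YYY}. For recent work on loop equations at the microscopic scale see \cite{BH}. The local law in Section 3 is weaker than those of \cite{YY,ER}. We prove it because we need it at the threshold, for irregular profiles, and together with gradient bounds.

Section 2 contains the basic identities and the plan of the proof. Section 3 gives a priori estimates, and Section 4 proves Theorem \ref{thm:main}.

Throughout, $n=W^{2+o(1)}$. We write $A\prec B$ or $A=O_\prec(B)$ if for all $\epsilon,p>0$ we have $|A|\le W^\epsilon B$ with probability at least $1-W^{-p}$ for large $W$, uniformly in the indices. A quantity is \emph{negligible} if it can be made $O(W^{-p})$ for any prescribed $p$; such quantities are dropped without comment. The distance $|a-b|$ is taken on the circle or on the interval. Two sites are \emph{near} if $|a-b|\le W\log^CW$. The constants $c,C$ change from line to line, and $m(z)$ is the Stieltjes transform of $\rho$.

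\section{Outline of the proof of Theorem \ref{thm:main}}
We deform one ensemble into another inside the following class.

\begin{definition}
A profile $J$ is admissible if it is symmetric, its rows sum to $1$, and $c\,1_{|a-b|\le cW}\le WJ_{ab}\le Ce^{-c|a-b|/W}$. A Hermitian matrix $H$ with independent entries is admissible, with such a profile $J$, if $\E|H_{ab}|^p\le C_pW^{-p/2}e^{-c|a-b|/W}$ for $p\ge2$, $\E H_{aa}=O(W^{-1})$, $\mathrm{Var}\,H_{aa}\ge c/W$, and for $a\ne b$
\[
\E H_{ab}=\E H_{ab}^2=0,\qquad \E|H_{ab}|^2=J_{ab}+O(W^{-2}e^{-c|a-b|/W}).
\]
\end{definition}
Let $w$ be a diagonal matrix of weights $w_a\asymp1/n$. Let $V$ be a real diagonal matrix which vanishes except possibly at one \emph{marked} site, where it is arbitrary. We allow $V\ne0$ only for Gaussian $H$. For $|\xi_i|+|\Im\xi_i|^{-1}\prec1$ and commuting variables $t_i$ with $t_i^2=0$ put
\begin{equation}\label{Z}
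G_i=(H+V-E-\xi_iw)^{-1},\qquad \cZ=\E\prod_{i=1}^k(1+t_i\Tr wG_i).
\end{equation}
Estimates are understood coefficientwise in $t$. If $V=0$ and $w=1/n\rho$, then $\E\prod s_n(\xi_i)$ is the top coefficient of $e^{\sum t_iE/2\rho}\cZ$.

At each site $a$ introduce a column $\phi_a=(\phi_a^\sigma)$ and a row $\bar\phi_a=(\bar\phi_a^\sigma)$ of formal variables. The index $\sigma$ runs over $k$ commuting and $k$ anticommuting components, and the $i$th components of both kinds share a diagonal matrix $z^\sigma=z^i$. For a polynomial $P$ define $\av P_H$ by Wick's rule with
\[
\av{\phi_a^\sigma\bar\phi_b^{\sigma'}}_H=\delta_{\sigma\sigma'}(H-z^\sigma)^{-1}_{ab}.
\]
All degrees are bounded. We write $\|P\|$ for the sum of the moduli of the coefficients, and call $P$ \emph{bounded} if $\|P\|\prec1$. Put
\[
K_{ab}=\bar\phi_a\phi_b,\qquad q_a=\phi_a\bar\phi_a,\qquad q[u]=\sum_au_aq_a,\qquad X_a=\sum_bJ_{ab}q_b .
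\]
With the usual supertrace, $\Str1=0$, $\Str q_a=K_{aa}$ and $\Str q_aq_b=K_{ab}K_{ba}$. Since $\av{K_{ab}}_H=0$, Wick's rule gives
\begin{equation}\label{wick}
\frac{\partial\av P_H}{\partial H_{ab}}=-\av{K_{ab}P}_H,\qquad
\av{((H-z^\sigma)\phi^\sigma)_aP}_H=\Av{\frac{\partial P}{\partial\bar\phi_a^\sigma}}_H,
\end{equation}
and the mirror identity with $\phi$ and $\bar\phi$ exchanged. In particular $\av P_H=P(0)$ for every polynomial $P$ in the $K_{ab}$. We use two settings.
\begin{itemize}
\item \emph{Mesoscopic:} each $z^i$ is $z=E+i\eta$ or $\bar z$. Here $\av P=\E\av P_H$, $\hat z_a=\hat z=\mathrm{diag}(z^\sigma)$, and $\hat m=\mathrm{diag}(m_\sigma)=m(\hat z)$.
\item \emph{Microscopic:} $z^i=E-V+\xi_iw$. Here $\av P=\E\av{P\exp\sum_{i,a}t_iw_aq_a^{ii}}_H$, where $i$ denotes the commuting components. We put $\Xi=\mathrm{diag}(\xi_i+t_i\,|\,\xi_i)$ and $\hat z_a=E-V_a+w_a\Xi$. Then $\av1=\cZ$ and $\Str\Xi=\sum t_i$.
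\end{itemize}
Expand $\log\E\exp(-\sum H_{ab}K_{ab})$ to a high fixed order, add the sources, and write the result as
\[
\cA=\frac12\sum_{a,b}J_{ab}\Str q_aq_b+\sum_a\Str\hat z_aq_a+\cA',\qquad \cA'=\sum_{a<b}g_{ab}(K_{ab},K_{ba})+\sum_ag_a(K_{aa}).
\]
The coefficients of $g_a$ are $O(W^{-1})$. The cubic coefficients of $g_{ab}$ are $O(W^{-3/2}e^{-c|a-b|/W})$, and the others are $O(W^{-2}e^{-c|a-b|/W})$. For Gaussian $H$ the $g_{ab}$ are quadratic.

\begin{proposition}\label{p:SD}
Suppose that the entries of the resolvents are $\prec1$. If $P$ is bounded and $\partial$ is the derivative in one of the variables $\phi_a^\sigma,\bar\phi_a^\sigma$, then
\begin{equation}\label{SD}
\av{\partial P+(\partial\cA)P}=0.
\end{equation}
Moreover $\dot\cZ=\av{\dot\cA}$ when we vary $E,V,w$, or the means and variances of a Gaussian $H$, or interpolate by $\sqrt sH+\sqrt{1-s}H'$ with an independent Gaussian $H'$.
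\end{proposition}
\pf{} Apply the cumulant expansion to the entries of $H$ in the second identity (\ref{wick}), or in $\dot\cZ$, and use the first identity. A change of one entry by $O_\prec(W^{-1/2})$ keeps the resolvent entries $\prec1$, by the resolvent expansion. The resolvents are always polynomially bounded. So the remainder is negligible. \qed

Apply (\ref{SD}) to $\bar\phi_a^{\sigma'}P$ and sum over $a$ with weights $\theta_a$. Then do the same for the mirror identity and subtract. With $\cL_a=(X_a+\hat z_a)q_a+1$ we obtain, for each matrix entry,
\begin{align}
\Av{\Big(\sum_a\theta_a\cL_a+\Omega\Big)P}&=\av{\partial_\theta P},\label{L}\\
\Av{\Big(\sum_{a,b}J_{ab}(\theta_a-\theta_b)q_aq_b+\sum_a\theta_a[q_a,\hat z_a]+\Omega\Big)P}&=\av{\partial_\theta P}.\label{ward}
\end{align}
In each case $\partial_\theta$ is a derivation that changes the upper index of one variable at a site $a$ and multiplies by $\pm\theta_a$, and $\Omega=-\partial_\theta\cA'$. Hence $\|\partial_\theta P\|\le C\|\theta\|_\infty\|P\|$. In (\ref{ward}) we have $\partial_\theta K_{ab}=(\theta_a-\theta_b)\phi_b\bar\phi_a$ up to sign, so $\Omega$ contains only differences of $\theta$.

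Roughly, (\ref{L}) places $X_a$ on the saddle surface $X^2+EX+1=0$, and (\ref{ward}) is the conservation of current. Using them, we first show that $X_a$ changes by $W^{-1/2}$ between near sites. Next we show that a local polynomial in the $K_{ab}$ has a very small average. The reason is that its leading part is an invariant function on the saddle surface, and hence a constant. To the precision we need, only the square of the gradient of $X$ survives. Its coefficient in $\dot\cA$ is the derivative of the resistance of the electric network $J$. This allows us to change the entries, the profile, the energy and finally $n$, keeping $\tau_n$ fixed.

\section{Preliminary results}
A vector $v$ is \emph{localized} at $y$ if $v_a\prec W^{-1}$ and $v$ is supported near $y$. If also $\sum v_a=0$, we call $q[v]$ a \emph{gradient} at $y$.

Split the sites into consecutive cells $I_1,\dots,I_L$ of length $\asymp W$, so small that $J_{ab}\ge c/W$ within a cell and between adjacent cells. A \emph{height function} $\theta$ is a function of the site modulo constants. On the circle it may be multivalued, and differences are taken along the shorter arc. Let $\bar\theta_j$ be its mean on $I_j$, and put
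\[
\inc\theta=\sum_j(\bar\theta_{j+1}-\bar\theta_j),\qquad \cD(\theta,\psi)=\frac12\sum_{a,b}J_{ab}(\theta_a-\theta_b)(\psi_a-\psi_b).
\]
Define the height function $h$ by $\cD(h,\cdot)=W\inc(\cdot)$. It is harmonic, $(1-J)h=0$, except in the two end cells of the interval. For a localized $v$ with zero sum, $(v,h)=\sum v_ah_a$ is computed with a local branch of $h$.

\begin{lemma}\label{l:lin}
Let $J$ be admissible and let $v$ be localized at $y$. Differences below are between near sites.
\begin{enumerate}
\item[(i)] If $|\varkappa|\le1$ and $|1-\varkappa|\ge c$, then $(1-\varkappa J)^{-1}v$ is localized at $y$, and $\|(1-\varkappa J)^{-1}\|_{\infty\to\infty}\prec1$.
\item[(ii)] If $\sum v_a=0$, there is a height function $\theta^v$ with $(1-J)\theta^v=v$ and $\inc\theta^v=(v,h)/W$. Its differences are $\prec W^{-1}$ and are supported near $y$.
\item[(iii)] For $C\le R\le L/2$ there is a height function $\psi$ with $\inc\psi=1/W$ and $\|(1-J)\psi\|_1\le C/R$. Its differences are $\prec1/RW$ and are supported within $RW\log^CW$ of $y$.
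\item[(iv)] The differences of $h$ are $\prec1$, and there is a gradient $q[v^y]$ at $y$ with $(v^y,h)=1$.
\end{enumerate}
\end{lemma}
\pf{} For real $u$, the pairs inside the cells give $(u,(1+J)u)=\frac12\sum J_{ab}(u_a+u_b)^2\ge c\|u\|_2^2$. So the spectrum of $J$ lies in $[-1+c,1]$, at a fixed distance from $1/\varkappa$. Hence $(1-\varkappa J)^{-1}$ is, up to a negligible error, a polynomial in $J$ of degree $\log^2W$ with coefficients at most $C^{\log^2W}$. This gives the support in (i). The bounds follow from $(1-\varkappa J)^{-1}=1+\varkappa J(1-\varkappa J)^{-1}$ and $\|J\|_{2\to\infty}\le CW^{-1/2}$.

Use $\mathsf x_j=(\theta|_{I_j}-\bar\theta_j,\ \sqrt W(\bar\theta_{j+1}-\bar\theta_j))$ as Euclidean coordinates of $\theta$. In these coordinates $c\le\cD\le C$, and the $(i,j)$ block of $\cD$ has norm at most $Ce^{-c|i-j|}$. By the Combes--Thomas estimate the blocks of $\cD^{-1}$ also decay exponentially. Pointwise bounds then follow from
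\begin{equation}\label{ptw}
|\theta_a-\bar\theta_j|\le|((1-J)\theta)_a|+CW^{-1/2}\sum_ie^{-c|i-j|}\|\mathsf x_i\|,\qquad a\in I_j.
\end{equation}
The functional $(v,\cdot)$ has blocks $\prec W^{-1/2}$ supported near $y$. Defining $\theta^v$ by $\cD(\theta^v,\cdot)=(v,\cdot)$, we get (ii). The functional $W\inc$ has blocks of norm $\sqrt W$, which gives the bound on $h$.

Let $\ell(\theta)$ be the sum of $\bar\theta_{j+1}-\bar\theta_j$ over $R$ consecutive cells at $y$, and let $\cD(\psi_0,\cdot)=\ell$. Then $(1-J)\psi_0$ is the difference of the uniform probability vectors of two cells, and $\inc\psi_0=\ell(\psi_0)+O(1/W)\asymp R/W$. So $\psi=\psi_0/(W\inc\psi_0)$ satisfies (iii). For $R=C$ we may take $v^y=(1-J)\psi$. \qed

The function $\theta=\theta^v-(v,h)\psi$ has $\inc\theta=0$. It can therefore be normalized as an ordinary vector with
\begin{equation}\label{theta}
\begin{gathered}
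\|\theta\|_\infty\prec W^{-1},\quad \|\theta\|_1\prec R,\quad \|(1-J)\theta-v\|_1\prec R^{-1},\\
\theta_a-\theta_b\prec W^{-1}\cK(a-y)\quad\text{for near }a,b,
\end{gathered}
\end{equation}
where $\cK(x)=(1+|x|/W)^{-2}+R^{-1}(1+|x|/RW)^{-2}$. The sum of $\cK$ over the cells is bounded. For this $\theta$ in (\ref{ward}), and for a localized $\theta$ in (\ref{L}), $\Omega$ is a sum of finitely many terms of the forms
\begin{equation}\label{Om}
W^{-1}\Omega_0\qquad\text{and}\qquad W^{-1/2}\sum_{a\ne b}k_{ab}\Psi_{ab}.
\end{equation}
Here $\Omega_0$ is bounded and has even degree at every site. The monomial $\Psi_{ab}$ involves only the near sites $a,b$ and has odd degree at both, $k_{ab}\prec W^{-2}$, and $\sum|k_{ab}|\prec1$.

We also need an identity. Let $k_{ab}\prec W^{-2}$ be supported near $y$, with $\sum_{a,b}k_{ab}=0$, and let $p_a$ be $q_a$ minus a constant matrix. Put $v_a=\sum_bk_{ab}$ and $v^a_b=k_{ab}-v_aJ_{yb}$. Then $q[v]$ and $Wq[v^a]$ are gradients at $y$, and
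\begin{equation}\label{bil}
\sum_{a,b}k_{ab}p_ap_b=\sum_ap_a\,q[v^a]+q[v]\sum_aJ_{ya}p_a .
\end{equation}
An antisymmetric kernel on near pairs splits into such pieces when multiplied by $\frac12(1_{I_j}(a)+1_{I_j}(b))$.

\begin{definition}
For $1\le R\le L$, an $R$-packet is a sum $\cC=\sum_\omega\delta_\omega P_\omega$, where $\delta_\omega$ is an entry of a gradient at $y_\omega$, $P_\omega$ has even degree at every site, and
\[
\sum_\omega\|P_\omega\|\prec1,\qquad \sum_{\omega:\,y_\omega\in I_j}\|P_\omega\|\prec R^{-1}\quad\text{for all }j.
\]
\end{definition}
An entry of a gradient is a $1$-packet. Put $G=(H-z)^{-1}$ and $\Lambda=\max|G_{ab}-m(z)\delta_{ab}|$.

\begin{theorem}\label{t:apr}
Let $H$ be admissible.
\begin{enumerate}
\item[(i)] For $\epsilon>0$ and $W^{-2+\epsilon}\le\eta\le2$ we have $\Lambda\prec(W\sqrt\eta)^{-1/4}$.
\item[(ii)] In the microscopic setting, uniformly in $V$, the entries of $G_i$ are $\prec1$. If $\cC_i$ are $R_i$-packets and $P$ is bounded, then $\av{\cC_1\cdots\cC_rP}\prec\prod_i(WR_i)^{-1/2}$.
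\end{enumerate}
\end{theorem}
The proof rests on the following lemma.

\begin{lemma}\label{l:pack}
In the mesoscopic setting let $W^{-2+\epsilon}\le\eta\le2$, and suppose that $\Lambda\prec W^{-\gamma}$ for some $0<\gamma\le1/2$. Then for $R_i$-packets $\cC_i$ and bounded $P$
\[
\av{\cC_1\cdots\cC_rP}_H\prec\varepsilon_1\cdots\varepsilon_r,\qquad \varepsilon_i=(WR_i)^{-1/2}+\sqrt\eta .
\]
\end{lemma}
\pf{} An even power of the modulus of the left side is, up to sign, an expression of the same kind. To see this, use a new set of components for each factor, with conjugate spectral parameters for the conjugate factors. So by Markov's inequality it suffices to bound $\av{\cdot}$. Let $\mathrm{odd}(\Psi)$ be the number of sites at which a monomial $\Psi$ has odd degree. Define $\|P\|_*$ like $\|P\|$, with the weight $W^{-\mathrm{odd}(\Psi)/2}$ on $\Psi$. We prove by induction on $r$ that
\begin{equation}\label{ind}
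\av{\cC_1\cdots\cC_rP}\prec\varepsilon_1\cdots\varepsilon_r\|P\|_* .
\end{equation}

\emph{A crude bound.} Put $p_a=q_a-\hat m$. Consider a product of entries of $p_{a_1},\dots,p_{a_j}$ and a bounded polynomial of degree $d$, which may depend on the $a_i$. Sum it over $a_1,\dots,a_j$ successively, each time with weights $\prec W^{-1}$ of total mass $\prec1$. Then
\begin{equation}\label{crude}
\text{the average of this sum is }\prec W^{-\gamma(j-d)}.
\end{equation}
Indeed, the terms in which $l$ indices repeat an earlier one have mass $\prec W^{-l}$. In each of their monomials at least $j-2l-d$ indices occur only once. In a Wick pairing such an index gives either $G_{aa}-m$ or an endpoint of two off-diagonal entries. So each of them contributes a factor $\Lambda$.

\emph{The case $r=0$.} Let $\mu_a=X_a-\hat m=\sum_bJ_{ab}p_b$. Since $1=-\hat m(X_a+\hat z)+\hat m\mu_a$, (\ref{SD}) gives
\[
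\av{\phi_a^\sigma P}=m_\sigma\Av{\frac{\partial P}{\partial\bar\phi_a^\sigma}+\frac{\partial\cA'}{\partial\bar\phi_a^\sigma}P+(\mu_a\phi_a)^\sigma P},
\]
and there is a mirror formula for $\bar\phi_a^\sigma$. Starting from a monomial $\Psi$, apply these formulas repeatedly to products of a monomial and entries of $\mu$'s, always at an odd site of the monomial. Each new term has a shorter monomial, or one more $\mu$, or an extra factor $O(W^{-1/2})$ in its total coefficient. The number of odd sites drops only when some $g_{ab}$ joins two odd sites. It then drops by two, at the cost of $W^{-3/2}$. Stop a branch when its coefficient is $O(W^{-\mathrm{odd}(\Psi)/2})$, which happens at the latest when no odd site is left, or when it has so many $\mu$'s that (\ref{crude}) gives this bound. All branches stop after a bounded number of steps. This proves (\ref{ind}) for $r=0$.

\emph{The induction step.} Let $\delta=q[v]^{\sigma\sigma'}$ be an entry of a gradient at $y$. If $z^\sigma=z^{\sigma'}$, use (\ref{L}) with the localized vector $\theta=-m_\sigma(1-m_\sigma^2J)^{-1}v$, which has zero sum, and
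\[
\cL_a=-\hat m^{-1}p_a+\mu_a\hat m+\mu_ap_a .
\]
If $z^\sigma\ne z^{\sigma'}$, use (\ref{ward}) with $\theta$ from (\ref{theta}), $R=\max(C,\lfloor\eta^{-1/2}\rfloor)$, and
\[
\sum_{a,b}J_{ab}(\theta_a-\theta_b)q_aq_b=\big[q[(1-J)\theta],\hat m\big]+\sum_{a,b}J_{ab}(\theta_a-\theta_b)p_ap_b .
\]
In this case $|m_\sigma-m_{\sigma'}|\ge c$, and both $[q[\theta],\hat z]$ and $q[(1-J)\theta-v]$ have entries of norm $\prec\sqrt\eta$. In both cases we obtain, after absorbing constant factors,
\begin{equation}\label{step}
\av{\delta P'}=\av{\partial_\theta P'}+\av{(\Omega+\sqrt\eta\,B+\mathcal N)P'}.
\end{equation}
Here $B$ is bounded and even at every site. By (\ref{bil}), $\mathcal N$ is a sum of products of an entry of $p_a$ and an entry of a gradient near $a$, with weights $\prec W^{-1}\cK(a-y)$.

Apply (\ref{step}) to each $\delta_\omega$ in $\cC_1$ and examine the terms.

First, $\|\Omega P\|_*\prec W^{-1}\|P\|_*$. Indeed, in the second sum in (\ref{Om}) each of the two indices either creates an odd site, gaining $W^{-1/2}$, or removes one, losing $W^{1/2}$ on a set of mass $\prec W^{-1}$. Since $W^{-1}\le\sqrt\eta\le\varepsilon_1$, the induction hypothesis bounds the terms with $\Omega$ and $B$. It also bounds the terms where $\partial_\theta$ acts on $P$ or on a cofactor $P_{\omega'}$ of any packet. These carry a factor $W^{-1}$, and $\cC_2,\dots,\cC_r$ remain packets.

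Next let $\partial_\theta$ act on a gradient $q[v']$ at $y'$ in $\cC_i$, $i>1$. It gives entries of
\[
q[\theta v']=\theta_{y'}q[v']+q[(\theta-\theta_{y'})v'].
\]
The first term is $W^{-1}$ times a gradient and is treated as before. The second has norm $\prec W^{-1}\cK(y'-y)$. Summing over both packets gives $W^{-1}\min(R_1^{-1},R_i^{-1})\le\varepsilon_1\varepsilon_i$, and we apply the hypothesis to the other $r-2$ packets.

Finally, $\mathcal N$ replaces $\cC_1$ by a new $R_1$-packet, because $\cK$ is summable over the cells. The cofactors of the new packet contain one more factor $p_a$. Repeat the step $j$ times on this packet. By (\ref{crude}) the remaining term is $\prec W^{-\gamma(j-d)}\|P\|$, with $d$ independent of $j$. A large $j$ gives (\ref{ind}). \qed

\pf{ of Theorem \ref{t:apr}} Put $T_{ab}=\sum_{a'}J_{aa'}|G_{a'b}|^2$ and $T=\max T_{ab}+W^{-1}$. We recall the standard bound (cf.\ \cite{EKYY})
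\begin{equation}\label{LT}
1(\Lambda\le W^{-\gamma})\,\Lambda^2\prec T .
\end{equation}
Let $G^{(a)}$ be the resolvent of the minor, so that $G^{(a)}_{a'b}=G_{a'b}-G_{a'a}G_{ab}/G_{aa}$. On the event in (\ref{LT}), the formula $G_{ab}=-G_{aa}\sum_{a'\ne a}H_{aa'}G^{(a)}_{a'b}$, Schur's formula, and the moment bounds for linear and quadratic forms give
\[
G_{ab}\prec\sqrt T\quad(a\ne b),\qquad 1/G_{aa}=-z-\sum_bJ_{ab}G_{bb}+O_\prec(\sqrt T).
\]
Thus $(1-m^2J)(G_{bb}-m)_b=O_\prec(\Lambda^2+\sqrt T)$, and Lemma \ref{l:lin}(i) gives (\ref{LT}). At $\eta=2$ all resolvents have norm at most $1/2$, so the displayed relations hold with $T=O(W^{-1})$ and with no restriction on $\Lambda$. The map $x\mapsto-1/(z+Jx)$ is then a contraction on $\{\Im x\ge0\}$, so $\Lambda\prec W^{-1/2}$ there.

Suppose that $\Lambda\prec W^{-\gamma}$ at some $\eta$, and put $g=W\sqrt\eta$. Take commuting components $1,2$ with parameters $z,\bar z$. Then $T_{ab}=\av{X_a^{12}\bar\phi_b^1\phi_b^2}_H$. For $|a-a'|\le RW$, the entries of $(X_a-X_{a'})/R$ are $R$-packets, by telescoping. Use Lemma \ref{l:pack}, average over $a'$, and recall that $\sum_{a'}T_{a'b}=\Im G_{bb}/\eta$. We get
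\[
T_{ab}\prec\sqrt{R/W}+R\sqrt\eta+(RW\eta)^{-1}.
\]
For $\eta\le W^{-2/3}$ the choice $R=(\eta g)^{-1/2}$ gives $T\prec g^{-1/2}$. For larger $\eta$ this already follows from $T\prec(W\eta)^{-1}$. Hence $\Lambda\prec g^{-1/4}\le W^{-\epsilon/8}$ by (\ref{LT}).

Now let $\eta W^{-\epsilon/32}\le\eta'\le\eta$ and $z'=E+i\eta'$. We have $G(z')=G+GBG$, where $B=z'-z+(z'-z)^2G(z')$ has norm at most $2\eta W^{\epsilon/32}$. With $\mathsf J=\mathrm{diag}(J_{a\cdot})$,
\[
\|\mathsf J^{1/2}G\|^2=\eta^{-1}\|\mathsf J^{1/2}\,\Im G\,\mathsf J^{1/2}\|\le C\eta^{-1}(\Lambda+W^{-1}),\qquad \|Ge_b\|^2\prec\eta^{-1}.
\]
So $T(z')\prec W^{-\epsilon/16}$ for all these $\eta'$. By (\ref{LT}) on a fine grid and continuity in $\eta'$, we get $\Lambda(z')\prec W^{-\epsilon/32}$. The previous paragraph then applies at $\eta'$. A bounded number of such steps proves (i).

For (ii) let $z=E+i\eta$ with $\eta=W^{-2+\epsilon}$. First suppose that $V=0$. Then $G_i=G+GBG$, where $B=\Gamma+\Gamma G_i\Gamma$ and $\Gamma=\xi_iw-\sqrt{-1}\,\eta$. Since $\|G_i\|\prec W^2$, we have $\|B\|\prec W^\epsilon\eta$. Hence $(G_i)_{ab}\prec W^\epsilon$, and therefore $\sum_{a,b}|B_{ab}|\prec W^{3\epsilon}$.

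Substitute $G+GBG$ for each propagator in the Wick average of a polynomial $P'$. The terms with $j$ insertions are products of $j$ entries of $B$ times the sum of those pairings of $P'\prod_{l\le j}\bar\phi_{a_l}\phi_{b_l}$, with propagator $G$, that have no pair inside the product. By inclusion--exclusion this sum is a combination of full averages of $P'$ times monomials, and the coefficients are products of entries of $G$. Thus
\[
|\av{P'}_{H,\,\text{micro}}|\prec W^{C\epsilon}\max_\Psi|\av{P'\Psi}_{H,z}|,
\]
where $\Psi$ runs over monomials of bounded degree and $C$ depends only on $\deg P'$. Apply Lemma \ref{l:pack} and let $\epsilon$ be small.

If $V\ne0$ at the site $a_0$, first pass in the same way from $G$ to $(H+V-z)^{-1}=G+GBG$. Here the only nonzero entry of $B$ is $-(V_{a_0}^{-1}+G_{a_0a_0})^{-1}$, which is bounded by (i). Then proceed as before. \qed

\section{Proof of Theorem \ref{thm:main}}
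From now on we use the microscopic setting. Let $m=m(E+i0)$ and $\bar m=1/m$ be the roots of $M(x)=x^2+Ex+1$, and put $M_a=M(X_a)$.

The matrices $M_a$ and the gradients are called \emph{small letters}. A \emph{word} is a product of small letters and matrices $X_a$. A \emph{diagram} is a product of factors $\Str A$ and $\bar\phi_aA\phi_b$, where the $A$ are words, possibly empty. The displayed $\bar\phi_a,\phi_b$ are its \emph{site letters}. A diagram is \emph{local} if all its letters are near one site. Every diagram is a polynomial in the $K_{ab}$, and every diagram other than the empty product $1$ vanishes at $\phi=\bar\phi=0$.

If (\ref{L}) or (\ref{ward}) is applied to a factor inside a diagram, the result consists of diagrams again, apart from the terms with $\Xi$. Indeed, the derivation cuts a matrix $q[u]$ at its term $u_a\phi_a\bar\phi_a$ and reconnects the ends. The coefficient is $\pm\theta_au_a$, and at most one small letter is lost. The same holds for (\ref{SD}) applied to a site letter.

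\begin{theorem}\label{thm:key}
Let $H$ be admissible.
\begin{enumerate}
\item[(i)] A product of a bounded polynomial and $p$ entries of small letters has average $\prec W^{-p/2}$.
\item[(ii)] A local diagram $P\ne1$ satisfies $\av P\prec W^{-3/2}$. If $P$ is a cubic monomial in $K_{ab},K_{ba}$, with $a\ne b$ near, then $\av P\prec W^{-2}$.
\item[(iii)] Let $H$ be Gaussian. Then $\av P\prec W^{-5/2}$ for every local diagram with at least two small letters, one of which is some $M_a$ or a gradient $q[v]$ with $(v,h)=0$. The same bound holds for $P=\Str g(X_a)$, if $g$ is a polynomial with bounded coefficients and $g'(m)=g'(\bar m)=0$.
\end{enumerate}
\end{theorem}
We postpone the proof and first deduce Theorem \ref{thm:main}. This needs two lemmas. For a site $a$ define a cubic polynomial $r$ by
\begin{equation}\label{r}
1=r(x)(V_a-E-x)+M(x)^2/M(V_a-E)^2 .
\end{equation}
Its coefficients are $O((1+|V_a|)^{-1})$, and $r(m)=(V_a+\bar m)^{-1}$, $r'(m)=r(m)^2$.

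\begin{lemma}\label{l:site}
If $H$ is Gaussian and $A$ is a word near $a$, then
\[
\av{\Str Aq_a}=\av{\Str Ar(X_a)}+w_a\av{\Str Ar(X_a)\Xi r(X_a)}+O_\prec\Big(\frac{W^{-5/2}}{1+|V_a|}\Big).
\]
\end{lemma}
\pf{} Insert (\ref{r}) with $x=X_a$ in front of $q_a$. The term with $M_a^2$ is bounded by Theorem \ref{thm:key}(iii). In the other term write $(V_a-E-X_a)q_a=1+w_a\Xi q_a-\cL_a$. By (\ref{L}) with $\theta=1_{\{a\}}$, the part with $\cL_a$ is $W^{-1}$ times a combination of local diagrams other than $1$. It is bounded by Theorem \ref{thm:key}(ii). In the part with $w_a\prec W^{-2}$ repeat the step, now using only Theorem \ref{thm:key}(i). \qed

\begin{lemma}\label{l:prof}
Let $H$ be Gaussian and $V=0$. Let $U$ be symmetric, with zero row sums and $|U_{ab}|\le CW^{-1}e^{-c|a-b|/W}$. Suppose that
\begin{equation}\label{res}
\sum_{a\in I}\sum_bU_{ab}(h_a-h_b)^2\prec W\quad\text{for every interval }I.
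\end{equation}
Then $\sum_{a,b}U_{ab}\av{\Str q_aq_b}\prec W^{-1/2}$.
\end{lemma}
\pf{} Put $k^j_{ab}=\frac12(1_{I_j}(a)+1_{I_j}(b))U_{ab}$, $u^j=(1+J)^{-1}k^j\mathbf 1$, and $U^j_{ab}=k^j_{ab}-J_{ab}(u^j_a+u^j_b)$. The $U^j$ are symmetric, have zero row sums, and add up to $U$. By Lemma \ref{l:lin}(i), their entries are $\prec W^{-1}$ and are supported near $y_j\in I_j$. The contribution of $U^j$ is
\[
\sum_a\av{\Str q[U^j_{a\cdot}](q_a-X_{y_j})}=\sum_a\av{\Str q[U^j_{a\cdot}](X_a-X_{y_j})}+O_\prec(W^{-3/2}).
\]
Here we used Lemma \ref{l:site}, Theorem \ref{thm:key}(i),(iii), and the fact that $M$ divides $r(x)-x$.

By Theorem \ref{thm:key}(iii), each of the two gradients $q[v]$ on the right may be replaced by $(v,h)q[v^{y_j}]$. So the contribution is $c_j\kappa_j+O_\prec(W^{-3/2})$, where $\kappa_j=\av{\Str q[v^{y_j}]^2}$ and $c_j\prec W$. Since $h$ is harmonic, $c_j=-\frac12\sum_{a,b}U^j_{ab}(h_a-h_b)^2$ unless $y_j$ is near an end of the interval. By (\ref{res}) the partial sums of the $c_j$ are $\prec W$. Theorem \ref{thm:key} gives $\kappa_j\prec W^{-3/2}$ and
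\[
\kappa_{j+1}-\kappa_j=\av{\Str q[v^{y_{j+1}}-v^{y_j}]\,q[v^{y_{j+1}}+v^{y_j}]}\prec W^{-5/2}.
\]
Sum by parts and use $L\prec W$. \qed

We now make four deformations. Each changes $e^{\sum t_iE/2\rho}\cZ$ by $O_\prec(W^{-1/2})$.

\medskip\noindent\textbf{Step 1: the entries.} Interpolate between $H$ and the Gaussian matrix with the same variances. Then $\dot\cZ=\av{\dot\cA'}$ involves only cumulants of order at least three. By Theorem \ref{thm:key}(ii), the off-diagonal cubic terms contribute $\prec nW\cdot W^{-3/2}W^{-2}$. The other terms contribute $\prec nW\cdot W^{-2}W^{-3/2}$. Both bounds are $\prec W^{-1/2}$. From now on $H$ is Gaussian.

\medskip\noindent\textbf{Step 2: the profile.} Call an admissible $J$ \emph{$D$-regular} if
\begin{equation}\label{reg}
\sum_bJ_{ab}(b-a)=O(1),\qquad \sum_{a\le y<b}J_{ab}(b-a)=D+O(W),
\end{equation}
except near the ends of the interval. On the circle these sums use a local coordinate. The profiles (\ref{bc}) are $D$-regular, and the condition is convex.

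For such $J$, away from the ends, the functional $\cD(\mathrm{id},\cdot)-D\inc(\cdot)$ has blocks $O(\sqrt W)$ in the coordinates $\mathsf x_j$. This is seen by testing it on a function with zero mean supported in one cell, and on a step function. The decay of $\cD^{-1}$ and (\ref{ptw}) then give
\[
h_a-h_b=(W/D)(a-b)+O_\prec(W^{-1})
\]
for near $a,b$ away from the ends. If $U$ is the difference of two $D$-regular profiles, then
\[
\frac12\sum_{a\in I}\sum_bU_{ab}(a-b)^2=\sum_{y\in I}\sum_{a\le y<b}U_{ab}(b-a)+O(W^3)\prec W^3 .
\]
So (\ref{res}) holds along the segment between them. By Lemma \ref{l:prof}, any $D$-regular profile may be replaced by $J_D$.

\medskip\noindent\textbf{Step 3: the energy.} Vary $E$, with $J=J_D$, $w=1/n\rho$ and $D\rho^2$ fixed. Put $\beta=E/(4-E^2)=-\dot\rho/\rho$. Then $\dot w=\beta w$ and $\dot J=2\beta(J^2-J)$, so
\[
\dot\cZ=\Av{\beta\sum_{a,b}(J^2-J)_{ab}\Str q_aq_b+\sum_a\Str q_a+\beta w\sum_a\Str\Xi q_a}.
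\]
Let $\ell(x)=\alpha+\beta x$ with $\alpha=(\beta E-1)/2$, so that $\ell(m)=(m^2-1)^{-1}$. The polynomial $\ell(x)(r(x)-x)-x$ is stationary at $m$ and $\bar m$, and $\ell r^2\equiv1+\ell$ modulo $M$. Lemma \ref{l:site} and Theorem \ref{thm:key} give
\[
\av{\Str\ell(X_a)(q_a-X_a)}=\av{\Str X_a}+w\av{\Str\Xi(1+\ell(X_a))}+O_\prec(W^{-5/2}).
\]
Sum over $a$ and use $\sum X_a=\sum q_a$. We get $\dot\cZ=-\rho^{-1}(1+\alpha)\Str\Xi\cdot\cZ+O_\prec(W^{-1/2})$. Since $(1+\alpha)/\rho$ is the derivative of $E/2\rho$, we may move to $E=0$, keeping $\tau_n$ fixed.

\medskip\noindent\textbf{Step 4: the size.} Let $E=0$, so that $m=i$. We first remove one site $a_0$ from a centred Gaussian ensemble with admissible variances $J$ and weights $w$. Write $\sigma_a=J_{a_0a}/(1-J_{a_0a_0})$. Mark $a_0$, let $V=V_{a_0}$ run from $0$ to $\infty$, and put
\[
\alpha=-\frac V{1+V^2},\qquad\beta=\frac{V^2}{1+V^2}.
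\]
At the same time add $-\alpha\sigma_a$ to $\E H_{aa}$, add $\beta J_{aa_0}\sigma_b$ to the variances, and add $\beta w_{a_0}\sigma_a$ to the weights. The matrix stays admissible with profile $J$. Primes will denote derivatives in $V$ for $\alpha,\beta$. With $X=X_{a_0}$, Theorem \ref{thm:key}(ii) gives
\[
\frac{d\cZ}{dV}=\av{\Str(-q_{a_0}+\alpha'X+\tfrac12\beta'X^2+\beta'w_{a_0}\Xi X)}+O_\prec\Big(\frac{W^{-5/2}}{1+V}\Big).
\]
Since $\alpha+\beta m=m-(V+\bar m)^{-1}$, we have $\alpha'+\beta'm=r(m)^2=r'(m)$. So $-r(x)+\alpha'x+\frac12\beta'x^2$ is stationary at $\pm i$, and $r^2\equiv\alpha'+\beta'x$ modulo $M$. Lemma \ref{l:site} and Theorem \ref{thm:key} now give
\[
\frac{d\cZ}{dV}=-\alpha'w_{a_0}\Str\Xi\cdot\cZ+O_\prec\Big(\frac{W^{-5/2}}{1+V}\Big).
\]
Also $d\cZ/dV=O(W^CV^{-2})$, because the row and column $a_0$ of $G_i$ are $O(W^C(1+\|H\|)/V)$. So it suffices to integrate up to a power of $W$. As $\alpha(0)=\alpha(\infty)=0$, the total change of $\cZ$ is $O_\prec(W^{-5/2})$. At $V=\infty$ the site has disappeared, and the remaining variances and weights are
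\begin{equation}\label{star}
J_{ab}+J_{aa_0}\sigma_b,\qquad w_b+w_{a_0}\sigma_b .
\end{equation}
This is the star--mesh transformation of electric networks.

Now let $n\le n'\le2n$ and $D'/n'=D/n$. Start from $J=J_{D'}$ on $n'$ sites, and remove one by one all sites except $y_j=\lceil jn'/n\rceil$, $j\le n$. If $A$ is the set of remaining sites at some stage, then (\ref{star}) gives
\[
J^A=J_{AA}+J_{AA^c}(1-J_{A^cA^c})^{-1}J_{A^cA},\qquad w^A=w_A+J_{AA^c}(1-J_{A^cA^c})^{-1}w_{A^c}.
\]
The walk $J$ enters $A$ with probability at least $c$ at each step, so the geometric series converge with the weight $e^{c'|a-b|/W}$. After relabelling, $J^A$ is therefore uniformly admissible and $w^A_a\asymp1/n$. The total error of all removals is $\prec nW^{-5/2}\prec W^{-1/2}$.

Away from the ends, the original position of a site is harmonic for $J_{D'}$, with current $D'$ through each cut. Both facts persist under (\ref{star}). Indeed, if $x$ is harmonic at $a_0$, then
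\[
\sum_{b\ne a_0}J_{aa_0}\sigma_b(x_b-x_a)=J_{aa_0}(x_{a_0}-x_a),
\]
so the new edges carry the current of the removed ones. The influence of the ends decays exponentially. Since $y_b-y_a=(b-a)n'/n+O(1)$, the final profile is $D$-regular.

The final weights arise by moving mass over distances $\prec W$. So they differ from the uniform weights with the same total by $(W/n)\sum_{j\le L}v_j$, where the $q[v_j]$ are gradients. By Theorem \ref{thm:key}(i), making them uniform costs $\prec W^{-1/2}$. Finally, Step 2 replaces the profile by $J_D$.

\medskip\noindent\textbf{Proof of (i).} Let $\Phi_{k,n}(\tau)$ be the moment in (i) for the Gaussian ensemble with $E=0$ and $J=J_{n/4\tau}$. By Steps 1--3, the moment for any ensemble is $\Phi_{k,n}(\tau_n)+O_\prec(n^{-1/4})$. By Step 4, $\Phi_{k,n'}(\tau)-\Phi_{k,n}(\tau)\prec n^{-1/4}$ for $n\le n'\le2n$. This holds along every sequence with $\log\tau/\log n\to0$, and hence uniformly. Summing over dyadic scales gives a limit $\Phi_k$, continuous in $\tau$, and proves (i). The proof allows $|\xi_i|=n^{o(1)}$.

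\medskip\noindent\textbf{Proof of (ii).} The functions $(1+x^2)\Im(x-\xi)^{-1}$ span a dense subspace of $C(\mathbb R\cup\{\infty\})$. So (i) implies that the moment measures of $\cX_n$ converge vaguely, to limits that depend only on $\tau$. We use the Minami estimate \cite[Theorem 3]{PSSS}: if a matrix is the sum of a block diagonal matrix with independent normalized GUE blocks and an independent Hermitian matrix, then the $k$th factorial moment of the number of its eigenvalues in an interval $I$ is at most $(Cn|I|)^k$. Up to a constant factor the Gaussian ensemble has this form, with the cells as blocks. So the limiting factorial moments are at most $(C|I|)^k$, uniformly in $\tau$. They determine a unique process $\cX_\tau$, and $\cX_n\to\cX_\tau$ in law. In particular $\cX_\tau$ almost surely has no point at a given location.

Next,
\begin{equation}\label{far}
\lim_{y\to\infty}\lim_{n\to\infty}\E|s_n(iy)-i\pi|^2=0.
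\end{equation}
Indeed, by Theorem \ref{t:apr}(i) the expectation tends to zero along $n=\lceil y^{1/\delta}\rceil$ for each small fixed $\delta$. It therefore does so for some $\delta=\delta(y)\to0$, and then (i) applies with $\xi=\pm iy$. Now write
\[
\zeta_n(\xi)=e^{-\xi\Re s_n(iy)}\zeta_{n,y}(\xi),\qquad \zeta_{n,y}(\xi)=\prod_j(1-\xi/x_j)e^{\xi x_j/(x_j^2+y^2)}.
\]
For large $|x_j|$ the $j$th factor is $1+O(x_j^{-2})$, and $\sum_{|x_j|>l}x_j^{-2}\le2\Im s_n(il)/l$. So for fixed $y$ the function $\zeta_{n,y}$ converges in law. By (\ref{far}), $\zeta_n$ is tight and is approximated in probability by $\zeta_{n,y}$ as $y\to\infty$. Hence $\zeta_n$ converges in law, and the zeros of the limit form $\cX_\tau$.

Replacing $E$ by $E+x/n\rho$ shows that $\cX_\tau$ is stationary and that $\Phi_1$ is constant in the upper half-plane. By (\ref{far}) the constant is $i\pi$, so the intensity is one.

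\medskip\noindent\textbf{Proof of (iii).} Let $W$ divide $n$, and put $D=W^2/3$. For a profile $J$ on the circle let $D(J)$ be the minimum of $\cD(\theta,\theta)/n$ over $\inc\theta=n$. If $J$ is admissible, the minimizer is proportional to $h$, so $\dot D(J)$ is proportional to $\sum\dot J_{ab}(h_a-h_b)^2$. If $J$ is invariant under the shift by $W$, so are the differences of the minimizer. Hence (\ref{res}) holds along any path of such profiles on which $D(J)$ is constant.

Let $d(s)=D((1-s)J_D+sB_0)$. The Dirichlet form of $B_{\mathsf b}$ is that of $B_0$ plus $\mathsf bW$ times the sum of the squared differences of consecutive block means. These differences equal $W$ for a function with periodic differences and $\inc\theta=n$. Therefore
\[
D((1-s)J_D+sB_{\mathsf b})=d(s)+s\,\mathsf bW^2 .
\]
The function $d$ is smooth and concave, with $d(0)=W^2/3$ and $d(1)=0$. Testing with $\theta=\mathrm{id}$ gives $d(s)\le(1-s)d(0)+sW^2/12$. So $\mathsf b(s)=(d(0)-d(s))/(sW^2)$ is nondecreasing, takes values in $[1/4,1/3]$, and ends at $1/3$. We get an admissible path of bounded length from $J_D$ to $B_{1/3}$, with $D(J)$ constant. By Lemma \ref{l:prof}, (i) and (ii) hold for the block model. At $E=0$ it has $\tau_n=3n/4W^2$, so $\cX_\tau=\cX^{\rm bl}_{4\tau/3}$.

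If $\tau_n\to0$ or $\infty$, then by (i) and the uniform factorial bounds the difference of the moment measures of $\cX_n$ and $\cX_{\tau_n}$ tends vaguely to zero. By Theorem \ref{thm:GR} and the same bounds, those of $\cX_{\tau_n}$ converge to the moment measures of the sine or the Poisson process. These processes are determined by their moments. \qed

\subsection{Proof of Theorem \ref{thm:key}}
\begin{lemma}\label{l:size}
Theorem \ref{thm:key}(i) holds. It remains true with an additional factor that is an $L$-packet, counted as two small letters.
\end{lemma}
\pf{} If no $M_y$ occurs, this is Theorem \ref{t:apr}(ii), since $(WL)^{-1/2}\prec W^{-1}$. We use induction on the number of $M$'s. Write
\[
M_y=\sum_aJ_{ya}\big((X_a+E)q_a+1\big)-\sum_aJ_{ya}(X_a-X_y)q_a .
\]
The second sum contains a gradient. In the first, the marked site contributes $W^{-1}$ times a bounded term, and we apply (\ref{L}) to the other sites. The terms with $\Omega$ and $\Xi$ have norm $\prec W^{-1/2}$. The derivation gains $W^{-1}$ and destroys at most one more small letter. If it acts on a gradient in the packet, that gradient is near $y$, which gains a further $L^{-1}$. If it acts on a cofactor, the packet survives. Each term has fewer $M$'s, and the induction hypothesis gives the required bound. \qed

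The equation $M(X)=0$ does not fix the signature of $X$. The next lemma does. Let $\Pi(x)$ be a polynomial that equals $1$ at $m$ and $0$ at $\bar m$, with the first four derivatives vanishing at both points. Put $\nu=\Str\Pi(X_y)$.

\begin{lemma}\label{l:nu}
For bounded $P$ we have $\av{\nu P}\prec W^{-5/2}$.
\end{lemma}
\pf{} For an even $(k|k)$ supermatrix $\mathsf P$ with indeterminate entries, $\prod_{j=-k}^k(\Str\mathsf P-j)$ lies in the ideal generated by the entries of $\mathsf P^2-\mathsf P$. To see this, localize the quotient algebra at a maximal ideal, and let $\mathsf P_0$ be the numerical reduction of $\mathsf P$. The matrix $\mathsf P\mathsf P_0+(1-\mathsf P)(1-\mathsf P_0)$ is invertible and conjugates $\mathsf P$ to $\mathsf P_0$. So $\Str\mathsf P$ is an integer in $[-k,k]$ in every localization.

Since $M^5$ divides $\Pi^2-\Pi$, it follows that $\nu$ equals $\nu^2$ times a polynomial in $\nu$, modulo terms with five small letters. By iteration and Lemma \ref{l:size}, it suffices to bound $\av{\nu^sP}$ for one large $s$.

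Let $R=W^{1/4}$, let $u$ be the uniform probability vector on $RW$ sites at $y$, and put $N=\sum u_aK_{aa}$. Since $\Str1=0$, $\nu$ is a constant times $N$ plus $R$ times a bounded combination of terms with a small letter. In the expansion of $\nu^s$, the terms with at least $s/2$ factors of the second kind are $\prec W^{-s/8}$. It remains to show that $\av{N^sP}\prec R^{-s/2}$ for all $s$ and bounded $P$.

Put $\gamma_a=u_a/\mathrm{Var}\,H_{aa}=O(1/R)$ and $\mathcal Y=\sum\gamma_a(H_{aa}-\E H_{aa})$, so that $\mathcal Y\prec R^{-1/2}$. We claim that $\E\,\mathcal Y^j\av{N^sP}_H\prec R^{-(j+s)/2}$ for all $j$. This is clear for $s=0$. The cumulant expansion in the diagonal entries gives
\[
\E\,\mathcal Y^{j+1}\av{N^{s-1}P}_H=-\E\,\mathcal Y^j\av{N^sP}_H+O(j/R)\,\E\,\mathcal Y^{j-1}\av{N^{s-1}P}_H+\dots
\]
The higher cumulants contribute terms $W^{-1/2}R^{-l}\,\E\,\mathcal Y^{j-l}\av{N^{s-1}P'}_H$ with bounded $P'$. The claim follows by induction on $s$. \qed

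An expression has \emph{order} $p$ if it is a linear combination, with total coefficient $\prec1$, of terms $W^{-j/2}P$, where $j\ge0$ and $P$ is a diagram with at least $p-j$ small letters. We write $O_p$ for such an expression with local diagrams, and $O_p=O_0$ for $p<0$. For Gaussian $H$ only even $j$ will occur.

\begin{lemma}\label{l:elim}
Let $P$ be a diagram with $p$ small letters. Let $P^\circ$ be obtained by contracting its site letters by Wick's rule with $\phi_a\bar\phi_b\mapsto\delta_{ab}Y_a$, where $Y_a=(X_a+V_a)/M(V_a-E)$. Then
\[
\av P=\av{P^\circ}+\av{P'}+O_\prec(W^{-(p+4)/2}),
\]
where $P'$ has order $p+1$ and is local if $P$ is.
\end{lemma}
\pf{} In front of a site letter $\phi_a$ insert
\[
1=Y_a(V_a-E-X_a)+M_a/M(V_a-E),
\]
and apply (\ref{SD}) to the first term. The derivatives of the site letters $\bar\phi_a$ give the Wick contractions. The derivatives of other letters gain $W^{-1}$ and lose at most one small letter. The terms from $\cA'$ gain at least $W^{-1/2}$, and the term with $M_a$ has one more small letter. The term with $w_a\Xi$ goes into the error, by Lemma \ref{l:size}. Repeat on the contracted terms. \qed

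At an unmarked site $Y_a=X_a$. So a diagram gains one order if its only site letters form a factor $q_a-X_a$. It also gains one order if it has an odd number of site letters at some site.

Fix a base point $y$. Put $Q=X_y$, $m_+=m$, $m_-=\bar m$, and $\Pi_\pm=(Q-m_\mp)/(m_\pm-m_\mp)$. Modulo multiples of $M_y$, the $\Pi_\pm$ are complementary projections and $Q\Pi_\pm=m_\pm\Pi_\pm$.

\begin{lemma}\label{l:small}
Let $P=\Str(\Pi_\epsilon S\,\Pi_{\epsilon'}A)P_1$ be local, with no site letters and with $p$ small letters. Suppose that $S$ is $M_y$ or a gradient $q[v]$. Then
\begin{equation}\label{red}
\av P=\av{O_{p+1}}+W^{-1}\av{O_{p-2}}+O_\prec(W^{-(p+3)/2}),
\end{equation}
unless $S=q[v]$, $\epsilon\ne\epsilon'$ and $(v,h)\ne0$. In that case (\ref{red}) holds with the error $O_\prec(W^{-(p+1)/2})$.
\end{lemma}
\pf{} Write $\mathsf d[u]=\sum u_a(q_a-Q)$, a gradient for localized $u$. We have
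\[
(X_a+E)q_a+1=M_y+(Q+E)(q_a-Q)+(X_a-Q)Q+(X_a-Q)(q_a-Q).
\]
Sum this against a localized $\theta$ and insert it in place of $S$. The last term gives order $p+1$, by Lemma \ref{l:elim}, after we write $q_a-Q=(X_a-Q)+(q_a-X_a)$. Since $m_\epsilon+E=-1/m_\epsilon$, the other terms give, modulo order $p+1$,
\begin{equation}\label{lin}
\Big(\sum_a\theta_a\Big)M_y-m_\epsilon^{-1}\,\mathsf d[(1-m_\epsilon m_{\epsilon'}J)\theta].
\end{equation}
On the other hand, (\ref{L}) applies to the sum over the unmarked sites. The derivation gives $W^{-1}O_{p-2}$, and the term with $\Xi$ is $\prec W^{-2}W^{-(p-1)/2}$. The marked site and the first term of (\ref{Om}) give $O_{p+1}$. So does the second term of (\ref{Om}), by Lemma \ref{l:elim}. Hence (\ref{red}) holds with (\ref{lin}) in place of $S$.

It remains to choose $\theta$. For $\epsilon=\epsilon'$ take $\theta=(1-m_\epsilon^2J)^{-1}v$ to obtain $q[v]$, and $\theta=(1-m_\epsilon^2J)^{-1}J_{y\cdot}$ to obtain $M_y$. Now let $\epsilon\ne\epsilon'$. The product $\Pi_\epsilon M_y\Pi_{\epsilon'}$ is a multiple of $M_y^2$. If $(v,h)=0$, then $\theta^v$ is a localized vector and (\ref{lin}) is a multiple of $q[v]$.

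In the remaining case use (\ref{ward}), with $\theta=\theta^v-(v,h)\psi$ and $R=\lfloor L/2\rfloor$. Put $k_{ab}=J_{ab}(\theta^v_a-\theta^v_b)$. Then
\[
\sum_{a,b}k_{ab}q_aq_b=[q[v],Q]+\sum_a(q_a-Q)\,\mathsf d[k_{a\cdot}].
\]
Between $\Pi_\epsilon$ and $\Pi_{\epsilon'}$ the commutator gives $(m_{\epsilon'}-m_\epsilon)q[v]$, modulo one more small letter. The sum gives order $p+1$, as before. By (\ref{bil}), the entries of $\sum J_{ab}(\psi_a-\psi_b)q_aq_b$ are $L$-packets. The entries of $\sum\theta_aw_a[q_a,\Xi]$ have norm $\prec W^{-1}$. The term $\Omega$ gives order $p+1$, although it is no longer local. By Lemma \ref{l:size}, these three contributions are $\prec W^{-(p+1)/2}$. The derivation acts on local letters only and gives $W^{-1}O_{p-2}$. \qed

We can now finish the proof. Put $[P]=\av P-\av P|_{t=0}\,\cZ$. By (\ref{wick}), $[1]=0$ and $[P]=\av P$ for every other diagram. Since $\cZ\prec1$, all the relations above hold for $[\,\cdot\,]$ as well.

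Let $P$ be a local diagram with $p$ small letters. Remove its site letters by Lemma \ref{l:elim}. Expand each $X_a$ and $M_a$ around $Q$, using that $X_a-Q$ is a gradient. Modulo $M_y$, replace each polynomial $g(Q)$ between two small letters by $g(m_+)\Pi_+^2+g(m_-)\Pi_-^2$. A factor $\Str g(Q)$ with no small letters is a multiple of $\nu$ modulo $M_y$, and Lemma \ref{l:nu} applies to it.

Thus, modulo $O_{p+1}$ and an error $O_\prec(W^{-(p+4)/2}+W^{-5/2})$, $P$ is a combination of products of supertraces $\Str\prod_i(\Pi_{\epsilon_i}S_i\Pi_{\epsilon_{i+1}})$. The signs in each trace are cyclic, and there are $p$ small letters $S_i$ in all. For $p=0$ this is a constant. For odd $p$ one of the traces has odd length, so some letter stands between equal projections. Lemmas \ref{l:size} and \ref{l:small} now give
\begin{equation}\label{rec}
[P]=\begin{cases}
[O_1]+O_\prec(W^{-2}),&p=0,\\
[O_{p+1}]+W^{-1}[O_{p-2}]+O_\prec(W^{-(p+3)/2}+W^{-5/2}),&p\text{ odd},\\
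W^{-1}[O_{p-2}]+O_\prec(W^{-(p+1)/2}),&p=2,4.
\end{cases}
\end{equation}

Suppose that $[P]\prec\varpi$ for all local diagrams. This is true with $\varpi=1$. For $p\ge3$ we have $[P]\prec W^{-3/2}$ by Lemma \ref{l:size}. Applying (\ref{rec}) for $p=2,1,0$ in turn, we get $[P]\prec W^{-3/2}+W^{-1/2}\varpi$ for all local diagrams. Three iterations prove the first claim of (ii).

For a cubic monomial in $K_{ab},K_{ba}$, repeat the elementary step in the proof of Lemma \ref{l:elim} until every term either has order at least four or has no site letters. The terms of the first kind and the errors are $\prec W^{-2}$. At the start, both $a$ and $b$ carry an odd number of site letters. The number of such sites drops only when a term of $\cA'$ joins two of them, and the coefficient of such a term is $O(W^{-3/2})$. So the terms of the second kind are $W^{-3/2}O_0$, and their bracket is $\prec W^{-3}$. This proves (ii).

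Finally let $H$ be Gaussian. Explicit powers of $W^{-1/2}$ are now even, and by (ii) any term with such a factor has bracket $\prec W^{-5/2}$. Hence $[P]\prec W^{-5/2}$ for $p\ge5$ by Lemma \ref{l:size}, and then for $p=4$ and $p=3$ by (\ref{rec}). Let $p=2$, and let one small letter be $M_y$ or a gradient with $(v,h)=0$. In the first case take this $y$ as the base point. The reduction above keeps that letter, so (\ref{red}) applies and gives $[P]=[O_3]+O_\prec(W^{-5/2})\prec W^{-5/2}$. If $g'(m)=g'(\bar m)=0$, then $\Str g(X_y)$ is a multiple of $\nu$ plus diagrams containing $M_y^2$. This proves (iii). \qed

\end{document}
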